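# Carleson's theorem for operator-valued functions and for unbounded Vilenkin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier series of a square-integrable operator-valued function converges bilaterally almost uniformly, and that the noncommutative Carleson maximal inequality holds for $2<p<\infty$. The results cover the trigonometric system, all Vilenkin systems, and the Vilenkin systems of the hyperfinite II$_1$ factor. For Vilenkin systems the exponent $2$ is sharp. For scalar functions we prove the Carleson–Hunt theorem for $1<p<\infty$ on every Vilenkin group, bounded or not.

## 1. Results

Let $\mathbf m=(m_k)_{k\ge0}$ be any sequence of integers $m_k\ge2$. Put $G_{\mathbf m}=\prod_k\mathbb Z_{m_k}$, $M_k=m_0\cdots m_{k-1}$ and $r_k(x)=e^{2\pi ix_k/m_k}$. If $n=\sum n_kM_k$ with $0\le n_k<m_k$, put $\phi_n=\prod r_k^{n_k}$. Let $\mathcal M$ be a von Neumann algebra with a normal faithful semifinite trace. We consider three settings, and denote the trace on $\mathcal N$ by $\tau$ in each.

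* **(T)** $\mathcal N=L_\infty(\mathbb T)\bar\otimes\mathcal M$ and $S_nf=\sum_{|j|\le n}\hat f(j)e^{2\pi ij\theta}$.
* **(V)** $\mathcal N=L_\infty(G_{\mathbf m})\bar\otimes\mathcal M$ and $S_nf=\sum_{j<n}\hat f(j)\phi_j$.
* **(R)** $\mathcal N=\mathcal R=\bigotimes_k\mathbb M_{m_k}$ and $S_nf=\sum_{j<n}\tau(V_j^*f)V_j$. Here $V_j=\bigotimes_kA_k^{j_{2k}}B_k^{j_{2k+1}}$, where $A_k,B_k$ are the clock and shift matrices and the digits of $j$ refer to $(m_0,m_0,m_1,m_1,\dots)$.

A sequence $f_n$ converges to $f$ *bilaterally almost uniformly* (b.a.u.) if for each $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|e(f_n-f)e\|_\infty\to0$. It converges *almost uniformly* if one can arrange $\|(f_n-f)e\|_\infty\to0$.

**Theorem 1.** In all three settings the following hold, with constants independent of $\mathcal M$ and $\mathbf m$.

(a) If $2<p<\infty$ and $f\in L_p(\mathcal N)$, there is $h\ge0$ with $\|h\|_p\le C_p\|f\|_p$ such that
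$$-h\le\operatorname{Re}S_nf\le h,\qquad -h\le\operatorname{Im}S_nf\le h\qquad\text{for all }n.$$

(b) If $f\in L_2(\mathcal N)$, the same holds with $\|h\|_{2,\infty}\le C\|f\|_2$.

(c) If $2<p<\infty$ and $f\in L_{p,1}(\mathcal N)$, there is $h\ge 0$ with $|S_nf|^2\le h$ for all $n$ and $\|h\|_{p/2}\le C_p\|f\|_{p,1}^2$.

For $f\in L_p(\mathcal N)$, we have $S_nf\to f$ b.a.u. if $2\le p<\infty$, and almost uniformly if $2<p<\infty$.

**Theorem 2.** For every $\mathbf m$, in (R) and in (V) with $\mathcal M=\mathcal R$, there is $f\in\bigcap_{p<2}L_p(\mathcal N)$ such that $\sup_n\|e(S_nf)e\|_\infty=\infty$ for every projection $e$ with $\tau(1-e)\le1/16$.

Thus Hunt's extension below $p=2$ fails for operator-valued Vilenkin series, including Walsh series. For scalar functions it holds.

**Theorem 3.** For every $\mathbf m$ and $1<p<\infty$,
$$\big\|\sup_n|S_nf|\big\|_{L_p(G_{\mathbf m})}\le C_p\|f\|_{L_p(G_{\mathbf m})},$$
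with $C_p$ independent of $\mathbf m$. In particular $S_nf\to f$ almost everywhere.

The proof of Theorem 1 also bounds the triangular Hilbert transform in the whole open local $L_2$ range.

**Theorem 4.** If $2<p_1,p_2,p_3<\infty$ and $\sum1/p_i=1$, then for operator-valued $F,G,H$ on $\mathbb R^2$,
$$\sup_{0<\varepsilon<R}\Big|\iiint_{\varepsilon<|x+y+z|<R}\frac{\tau\big(F(x,y)G(y,z)H(z,x)\big)}{x+y+z}\,dx\,dy\,dz\Big|\le C_{p_1,p_2,p_3}\|F\|_{p_1}\|G\|_{p_2}\|H\|_{p_3}.$$

### Previous results

The scalar trigonometric theorem is due to Carleson and Hunt [2, 11], and the Walsh case to Billard and Sjölin [1, 18]. Gosselin [8] treated bounded sequences $\mathbf m$. For unbounded $\mathbf m$, Young proved norm convergence and almost everywhere convergence of lacunary partial sums [19, 20].

For operator-valued functions and arbitrary $\mathbf m$, the known estimates concern one partial sum at a time. Uniform $L_p$ bounds are due to Dodds, Ferleger, de Pagter and Sukochev [6]. Hong and Zhao [10] proved the uniform weak $(1,1)$ bound, and Chen and Hong [3] treated UMD spaces. Almost uniform convergence has been studied for summability means [4, 9, 13]. Hytönen and Lacey [12] proved almost everywhere convergence in the norm of $L_p(\mathcal M)$, which does not provide an operator majorant. The scalar case $p_1=p_2=p_3=3$ of Theorem 4 was recently proved by OpenAI [15, 16].

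To my knowledge Theorems 1 and 2 are new, as are Theorem 3 for arbitrary $\mathbf m$ and the remaining cases of Theorem 4. I do not settle the noncommutative strong $(2,2)$ inequality, or setting (T) for $p<2$.

### Method

We write the Carleson operator as a triangular form, as in [14]. We use a truncation of the energy $\tau(F^*F+GG^*)^{3/2}$. That energy, and the auxiliary energies involving a single function, come from [15, 16].

There are two new ingredients. The first is a rigidity lemma: if the energy increases little, then after a change of frame all three functions are nearly constant. It turns a norm bound on one cyclic group into a bound by an energy increment, and these increments telescope over a product of cyclic groups. The second is a stopping argument that reaches $L_2$ and all larger exponents.

Standard facts on noncommutative $L_p$ and Lorentz spaces can be found in [7].

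## 2. Trace inequalities

Let $\mathcal A$ be semifinite. We write $\tau$ for its trace and for the usual trace on $B(\mathcal H)\bar\otimes\mathcal A$. Apart from projections and other bounded multipliers, operators in Sections 2–5 lie in $L_2\cap L_\infty$. Implied constants in these sections are absolute. We use operator monotonicity of the square root, and the fact that $A^*A\le B^*B$ implies $A=VB$ for a contraction $V$.

Let $\Phi(u)=u^{3/2}$ for $0\le u\le25$ and $\Phi(u)=\frac{15}2u-\frac{125}2$ for $u\ge25$. Put $\Psi(A)=\tau\Phi(A^*A)$. For functions, $\Psi$ and the norms include integration over the variables.

Both $\Phi(u)$ and $\Phi(t^2)$ are convex and increasing. Hence $\Psi$ is convex, is invariant under adjoints, and does not increase under multiplication by contractions. Write $A_l=A1_{(1,\infty)}(|A|)$ and $A_s=A-A_l$. Then
$$\Psi(A+B)\le4\Psi(A)+4\Psi(B),\qquad \|A_s\|_3^3+\|A_l\|_2^2\le\Psi(A)\le\min(\|A\|_3^3,\,8\|A\|_2^2).\tag{2.1}$$
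For positive $A,A'$ put
$$d(A,A')=\tau\big((A-A')(A^{1/2}-A'^{1/2})\big)=\tau\big((A^{1/2}+A'^{1/2})(A^{1/2}-A'^{1/2})^2\big).$$

**Lemma 2.1.**

(a) If $W,D\ge0$ and $\|D\|_\infty\le2$, then
$$\|(W-D)D^{1/2}\|_2^2+\Psi(W-D)\lesssim\Psi(W)-\Psi(D)-\tfrac32\tau\big(D(W^2-D^2)\big).$$

(b) If $\|Z\|_\infty\le2$, then $\Psi(Z+Y)-\Psi(Z)\le3\operatorname{Re}\tau(|Z|Z^*Y)+C\|Y\|_2^2$.

(c) For positive operators, $d(A+B,A'+B')\le2d(A,A')+2d(B,B')$.

*Proof.* (a) Let $W_1=\min(W,5)$ and $Y=W_1-D$. Expanding shows that the right side equals
$$\tau\big((W_1+\tfrac12D)Y^2\big)+\tfrac32\tau\big((5-D)(W^2-W_1^2)\big).$$
The second term is at least $\|W-W_1\|_2^2$. The first controls $\|YD^{1/2}\|_2^2$, and also
$$\|Y\|_3^3=\tau\big((W_1-D)Y|Y|\big)\le\tau\big((W_1+D)Y^2\big).$$
Now use (2.1).

(b) Let $W=\min(|Z+Y|,5)$. By convexity of $\tau\Phi$, the left side is at most $\frac32\tau(W(Z^*Y+Y^*Z+Y^*Y))$. A 1-Lipschitz function is 1-Lipschitz on self-adjoint operators in the $L_2$ norm. Applying this to self-adjoint dilations gives $\|W-|Z|\|_2\le\sqrt2\|Y\|_2$, and (b) follows.

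(c) Let $Y=(A+B)^{1/2}-(A'+B')^{1/2}$ and let $d_0$ be the left side. Then $d_0=\tau((A-A')Y)+\tau((B-B')Y)$. With $S=A^{1/2}+A'^{1/2}$, Cauchy–Schwarz and operator monotonicity give
$$\tau((A-A')Y)=\operatorname{Re}\tau\big(S(A^{1/2}-A'^{1/2})Y\big)\le d(A,A')^{1/2}\tau(SY^2)^{1/2}\le d(A,A')^{1/2}d_0^{1/2}.$$
The same holds for $B$. ∎

## 3. The rigidity lemma

Let $\Omega$ be a set of $m$ points with uniform probability. Let $F,G,H:\Omega^2\to\mathcal A$, and let $\mathbf F=(m^{-1}F(x,y))_{x,y}$, $\mathbf G$, $\mathbf H$ be the associated matrices. Let $\pi$ be a probability on $\Omega^3$ whose three two-variable marginals are uniform. Put
$$\mathcal D_2=\mathbb E_\pi\,\tau\Phi\big(|F(x,y)|^2+|G(y,z)^*|^2\big)-\tau\Phi\big(|\mathbf F|^2+|\mathbf G^*|^2\big).$$
Define $\mathcal D_3$ from $(G,H)$ and $\mathcal D_1$ from $(H,F)$ cyclically, and put $\mathcal D=\mathcal D_1+\mathcal D_2+\mathcal D_3$.

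Let $\kappa_j$ be finitely many scalar functions on $\Omega^3$. Assume that each has mean zero in every variable, and is the kernel of a contraction on $L_2(\Omega)$ whenever one variable is fixed. For orthogonal projections $P=(P_j)$ with sum $1$, put
$$T_P(F,G,H)=\sum_j\mathbb E_{x,y,z}\,\kappa_j(x,y,z)\,\tau\big(F(x,y)G(y,z)P_jH(z,x)\big).$$
Here $x,y,z$ are independent.

**Lemma 3.1.** Suppose that $\mathbf F,\mathbf G,\mathbf H$ are contractions and that each $P_j$ commutes with all the operators
$$\mathbb E_yG(y,z)^*G(y,z')+\mathbb E_xH(z,x)H(z',x)^*.\tag{3.1}$$
Then there are $F',G',H':\Omega^2\to\mathbb M_{2m}(\mathcal A)$ and orthogonal projections $P'_j$ with sum $1$ such that
$$|T_P(F,G,H)-T_{P'}(F',G',H')|+\Psi(F')+\Psi(G')+\Psi(H')\lesssim\mathcal D.$$
Moreover $\|F'\|_\infty\le2\|F\|_\infty$, and likewise for $G'$ and $H'$.

*Proof.* **Change of frame.** Let $Z_2(y)$ be the column with entries $m^{-1/2}F(x,y)$ and $m^{-1/2}G(y,z)^*$, for $x,z\in\Omega$. Take its polar decomposition $Z_2(y)=W_2(y)U_2(y)$, where $W_2=|Z_2^*|$, and put $D_2=(\mathbb E_yW_2^2)^{1/2}$. With $\mathbf Z=\binom{\mathbf F}{\mathbf G^*}$ we have $D_2^2=\mathbf Z\mathbf Z^*$. Thus $\|D_2\|_\infty\le2$, and $\Psi(D_2)$ is the term subtracted in $\mathcal D_2$.

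Define $Z_i,W_i,U_i,D_i$ cyclically for $i=1,3$, and put
$$\tilde F=U_1(x)F(x,y)U_2(y)^*,\quad\tilde G=U_2(y)G(y,z)U_3(z)^*,\quad\tilde H=U_3(z)H(z,x)U_1(x)^*.$$

The operator (3.1) is $Z_3(z)^*Z_3(z')$. Hence the spaces spanned by the ranges of $Z_3(z)P_j$, $z\in\Omega$, are orthogonal for different $j$. Let $P_j'$ be their projections, with one enlarged so that the sum is $1$. Then $P_j'Z_3=Z_3P_j$. Consequently $P_j'U_3=U_3P_j$, and $P_j'$ commutes with $D_3$. Each $U_i^*U_i$ acts as the identity on the two adjacent functions, so
$$T_P(F,G,H)=T_{P'}(\tilde F,\tilde G,\tilde H).$$

**The new functions are nearly constant.** Let
$$R=|\tilde F|^2+|\tilde G^*|^2=U_2(|F|^2+|G^*|^2)U_2^*.$$
Then $\mathbb E_\pi(R\mid y)=W_2(y)^2$, $\mathbb E_\pi R=D_2^2$, and $\mathcal D_2=\mathbb E_\pi\tau\Phi(R)-\Psi(D_2)$.

For a random operator $A$ write $Q(A)=\|AD_2^{1/2}\|_2^2+\Psi(A)$. Average Lemma 2.1(a) with $W=R^{1/2}$, and again with $W=W_2$. The linear terms vanish. Using Jensen's inequality in the second case, we get
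$$Q(R^{1/2}-D_2)+Q(W_2-D_2)\lesssim\mathcal D_2.\tag{3.2}$$

Write $\delta_y=\mathrm{id}-\mathbb E_y$. The operator $\tilde F(x,y)$ is $\sqrt m\,U_1(x)$ times the row of $W_2(y)$ indexed by $x$. Replacing $W_2(y)$ by $D_2$ gives a function independent of $y$. Therefore
$$\|(\delta_y\tilde F)D_2^{1/2}\|_2^2\le\|(W_2-D_2)D_2^{1/2}\|_2^2\lesssim\mathcal D_2.\tag{3.3}$$

Next write $\tilde F=VR^{1/2}=VD_2+V(R^{1/2}-D_2)$ with contractions $V(x,y,z)$. Apply $\mathbb E_\pi(\,\cdot\mid x,y)$ and then $\delta_y$. This gives $\delta_y\tilde F=V'D_2+Y$, where $\|V'\|_\infty\le2$ and $Q(Y)\lesssim\mathcal D_2$ by (3.2) and convexity. Since $|V'D_2|\le2D_2$,
$$\|V'D_2\|_3^3\le2\|V'D_2\,D_2^{1/2}\|_2^2=2\|(\delta_y\tilde F-Y)D_2^{1/2}\|_2^2\lesssim\mathcal D_2.$$
Hence
$$\Psi(\delta_y\tilde F)\lesssim\mathcal D_2.\tag{3.4}$$
By symmetry, (3.3) and (3.4) hold for each function in each of its variables, with the weight $D_i^{1/2}$ on the corresponding side.

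Put $F_0=\mathbb E\tilde F$ and $F'=\tilde F-F_0=\delta_y\tilde F+\mathbb E_y\delta_x\tilde F$. Define $G_0,G',H_0,H'$ likewise. The asserted bounds on $F',G',H'$ follow from (3.4).

**Terms with a constant factor.** We have
$$T_{P'}(\tilde F,\tilde G,\tilde H)-T_{P'}(F',G',H')=T_{P'}(F_0,\tilde G,\tilde H)+T_{P'}(F',G_0,\tilde H)+T_{P'}(F',G',H_0).$$
Since $|G_0|^2\le\mathbb E|\tilde G|^2\le D_3^2$ and similarly $|G_0^*|^2\le D_2^2$, polar decomposition gives $G_0=D_2^{1/2}VD_3^{1/2}$ for a contraction $V$.

The mean-zero conditions show that the middle term equals $T_{P'}(\delta_y\tilde F,G_0,\delta_z\tilde H)$. Move $D_3^{1/2}$ past $P_j'$, fix $x$, and use the contraction property of the kernels. This bounds the term by
$$\|(\delta_y\tilde F)D_2^{1/2}\|_2\,\|D_3^{1/2}\delta_z\tilde H\|_2\lesssim\mathcal D.$$
The other two terms equal $T_{P'}(F_0,\delta_y\tilde G,\delta_x\tilde H)$ and $T_{P'}(\delta_x\tilde F,\delta_z\tilde G,H_0)$. They are bounded in the same way, fixing $z$ and $y$ respectively. ∎

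## 4. Summing over scales

We treat two models together. Each has a group $\Gamma$, sets $\Gamma_0\supset\dots\supset\Gamma_N$, kernels $K_k$, and forms
$$\Lambda_k(F,G,H)=\iiint\tau\big(F(x,y)G(y,z)K_k(x+y+z)H(z,x)\big)\,dx\,dy\,dz,\qquad\Lambda=\sum_{k=0}^{N-1}\Lambda_k.$$

**The real model.** Here $\Gamma=\mathbb R$, $\ell_k=3^{-k}\ell_0$ and $\Gamma_k=[-\ell_k/2,\ell_k/2)$. Let $\eta$ be the threefold convolution of $1_{[1/6,1/2]}-1_{[-1/2,-1/6]}$, and let $K_k(t)=\ell_k^{-1}\eta(t/\ell_k)$. A *triple* consists of compactly supported simple functions. Null sets are ignored.

**The Vilenkin model.** Here $\Gamma=\prod_{k<N}\mathbb Z_{m_k}$ with probability measure, and $\Gamma_k=\{x:x_0=\dots=x_{k-1}=0\}$. Let $\sigma$ be a unitary representation of $\Gamma$ in $\mathcal A$. Let $\mathbf e_k$ be the $k$th unit vector, and let $P_{k,j}$ be the spectral projection of $\sigma(\mathbf e_k)$ at $e^{2\pi ij/m_k}$. Put
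$$K_k(t)=M_k1_{\Gamma_k}(t)\sum_{j=0}^{m_k-1}P_{k,j}\sum_{a=1}^jr_k(t)^{-a}.$$
A *triple* is required to be covariant:
$$F(x-u,y+u)=F(x,y),\quad G(y+u,z)=G(y,z)\sigma(u),\quad H(z,x+u)=\sigma(u)H(z,x).\tag{4.1}$$

In either model, a *$k$-window* is a translate of $\Gamma_k$ with normalized measure. For windows $I,J$, let $F_{IJ}$ be the integral operator with kernel $F|_{I\times J}$. With $I=x+\Gamma_k$, $J=y+\Gamma_k$ and $L=-x-y+\Gamma_k$, define
$$\mathcal E_k=\iint\Big[\Psi\binom{F_{IJ}}{G_{JL}^*}+\Psi\binom{G_{JL}}{H_{LI}^*}+\Psi\binom{H_{LI}}{F_{IJ}^*}\Big]dx\,dy,$$
$$\mathcal P_k=\iint\big[\Psi(F_{IJ})+\Psi(G_{JL})+\Psi(H_{LI})\big]dx\,dy.$$
Put $E_k=\mathcal E_k+\beta\mathcal P_k$, where $\beta=0$ in the Vilenkin model and $\beta$ is a large absolute constant in the real model.

The map $F|_{I\times J}\mapsto F_{IJ}$ is isometric on $L_2$ and contractive on $L_\infty$, hence contractive on $L_3$. By (2.1),
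$$0\le E_k(F,G,H)\lesssim B(F,G,H):=\Psi(F)+\Psi(G)+\Psi(H).\tag{4.2}$$

For $M\ge2$, say that a triple has *type $M$* if one of its functions has supremum norm at most $1$ and another has supremum norm at most $M$. The following one-step property will be verified in Section 5.

> $(O_\alpha)$ If a triple has type $M$ and its integral operators on all pairs of $k$-windows are contractions, then $|\Lambda_k|\lesssim(\log M)^\alpha(E_{k+1}-E_k)$.

**Proposition 4.1.** If $(O_\alpha)$ holds, then every triple of type $M$ satisfies
$$|\Lambda(F,G,H)|\lesssim(\log M)^{\alpha+1}B(F,G,H).$$
In the real model we take $F,G,H$ to be step functions on rectangles.

*Proof.* Permuting the variables, and taking adjoints if necessary, we may suppose $\|F\|_\infty\le1$ and $\|H\|_\infty\le M$. This preserves the energies. In the Vilenkin model it may move the kernel and the representation from the variable $z$ to $x$ or $y$. The proof allows for this.

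**Step 1: triples that vary with the scale.** Call a sequence of triples $(F_k,G_k,H_k)_{k<N}$ *admissible with cost $\Sigma$* if the following hold.

1. We have $\|F_k\|_\infty\le1$ and $\|H_k\|_\infty\le M$. For every $k$-window $L$ and all $x,y$,
$$\mathbb E_{z\in L}|G_k(y,z)^*|^2\le1,\qquad\mathbb E_{z\in L}|H_k(z,x)|^2\le1.$$
2. For $k\ge1$, each increment $R=F_{k-1}-F_k$, $G_{k-1}-G_k$, $H_{k-1}-H_k$ is unchanged by multiplication by some projection-valued function $p$. This multiplication is on a side corresponding to $x$ or $y$: either side for $F$, the left for $G$, and the right for $H$. When that variable is fixed, $p$ is constant in the other variable on the members of a partition into $k$-windows.
3. Summing over all these increments, $B(F_{N-1},G_{N-1},H_{N-1})+\sum(\|R\|_2^2+\|p\|_1)\le\Sigma$.

We claim that
$$\Big|\sum_k\Lambda_k(F_k,G_k,H_k)\Big|\lesssim(\log M)^\alpha\Sigma.\tag{4.3}$$
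By condition 1 and Minkowski's inequality, the integral operators of the $k$th triple on $k$-windows are contractions. Apply $(O_\alpha)$, sum over $k$, and use (4.2). It remains to prove
$$E_k(F_{k-1},G_{k-1},H_{k-1})-E_k(F_k,G_k,H_k)\lesssim\sum(\|R\|_2^2+\|p\|_1),\tag{4.4}$$
where the sum is over the three increments at step $k$.

Drop the index $k$ from the functions, and put $X_J=|F_{IJ}|^2+|G_{JL}^*|^2$ and $X_I=|H_{LI}|^2+|F_{IJ}^*|^2$. Apply Lemma 2.1(b) to each term of $E_k$. The quadratic errors integrate to $O(\sum\|R\|_2^2)$.

Consider the linear terms for an increment $R=Rp$ of $F$. They pair $R_{IJ}$ with $F_{IJ}X_J^{1/2}$, $X_I^{1/2}F_{IJ}$ and $|F_{IJ}^*|F_{IJ}$. Each of these has the form $YX_J^{1/2}$ with $\|Y\|_\infty\le2$. Let $\bar p$ be multiplication by $\bar p(y')=\bigvee_{x'\in I}p(x',y')$. Then $R_{IJ}=R_{IJ}\bar p$, so each pairing is at most $2\|X_J^{1/2}\bar p\|_2\|R_{IJ}\|_2$. By condition 1,
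$$\|X_J^{1/2}\bar p\|_2^2=\|F_{IJ}\bar p\|_2^2+\|\bar pG_{JL}\|_2^2\le2\,\mathbb E_{y'\in J}\tau(\bar p(y')).$$
The join defining $\bar p$ involves only the two endpoint values in the real model, and one value in the Vilenkin model. So the last expression integrates to at most $4\|p\|_1$. The other increments are treated in the same way, using $X_J$ or $X_I$ according to the side on which $p$ acts. This proves (4.4) and (4.3).

**Step 2: stopping projections.** Write $B=B(F,G,H)$. Let $w_k(y,z)$ be the average of $G_lG_l^*$ in $z$ over the cells $\ell_k[a,a+1)$, $a\in\mathbb Z$, or over the cosets of $\Gamma_k$. For $i\ge0$, take Cuculescu's projections [5]:
$$q^i_{-1}=1,\qquad q^i_k=q^i_{k-1}1_{[0,4^i]}(q^i_{k-1}w_kq^i_{k-1}),\qquad p^i_k=q^i_{k-1}-q^i_k.$$
They satisfy
$$q^i_kw_kq^i_k\le4^i,\qquad\sum_k\|p^i_k\|_1\le4^{-i}B,\qquad\sum_k\|p^i_kG_l\|_2^2\le B.\tag{4.5}$$
Put $G^i_k=G_s+q^i_kG_l$. Using the averages of $H_l^*H_l$ in $z$, define $H^i_k=H_s+H_l\tilde q^{\,i}_k$ in the same way. Write $G^i,H^i$ for these sequences, and put $\Delta G^i=G^i-G^{i-1}$ and $\Delta H^i=H^i-H^{i-1}$. We have $G^i=G$ for large $i$, and $H^i=H$ for $i\ge i_0:=\lceil\log_2M\rceil$.

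For $i\ge1$ define
$$e^i_k(x,y)=\bigvee_{j\le k}\ \bigvee_{a=-2}^2(p^i_j\vee p^{i-1}_j)(y,-x-y+a\ell_j).$$
In the Vilenkin model omit the shifts $a\ell_j$. These projections increase with $k$, their increments have the constancy required in condition 2, and $\|e^i_{N-1}\|_1\lesssim4^{-i}B$. When $K_k(x+y+z)\ne0$, the projection $e^i_k(x,y)$ dominates both $1-q^i_k(y,z)$ and $1-q^{i-1}_k(y,z)$. Hence
$$\Lambda_k(F,\Delta G^i_k,\,\cdot\,)=\Lambda_k(Fe^i_k,\Delta G^i_k,\,\cdot\,).\tag{4.6}$$
Symmetrically, there are projections $\tilde e^{\,i}_k$ that let us replace $F$ by $\tilde e^{\,i}_kF$ when the third argument is $\Delta H^i_k$.

Two points need checking in the Vilenkin model. First, the translations in (4.1) preserve the partitions and can be combined to preserve $x+y+z$. Averages, spectral calculus and joins commute with unitary conjugation. So all the triples just constructed are covariant. Second, if the kernel stands at $y$, then (4.6) requires $e^i_k$ to commute with $K_k$. In that case translating $x$ by $u$ conjugates $e^i_k(x,y)$ by $\sigma(\pm u)$. Since $e^i_k$ is unchanged when $u=\mathbf e_k$, it commutes with all $P_{k,j}$. The same applies to $\tilde e^{\,i}_k$ if the kernel stands at $x$.

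**Step 3: summation.** Extend $\Lambda$ to sequences by the sum in (4.3). Telescoping and (4.6) give
$$\Lambda(F,G,H)=\Lambda(F,G^0,H^0)+\sum_{i\ge1}\Lambda(Fe^i,\Delta G^i,H^i)+\sum_{i=1}^{i_0}\Lambda(\tilde e^{\,i}F,G^{i-1},\Delta H^i).$$

In a term of index $i\le i_0$, multiply the second and third arguments by $2^{-i-2}$. Every window meets at most two cells, so (4.5) gives condition 1. By (4.5) and (2.1), the resulting sequence is admissible with cost $O(4^{-i}B)$. By (4.3), each of these $2i_0+1$ terms is $O((\log M)^\alpha B)$.

For $i>i_0$, the third argument is the constant sequence $H$, and $\|H\|_3^3\le2^{i_0}B$. Multiply the second argument by $2^{-i-2}$ and the third by $\theta=2^{-i_0}4^{-(i-i_0)/3}$. Then $\|\theta H\|_\infty\le1$ and $\Psi(\theta H)\le4^{-i}B$, so the cost is again $O(4^{-i}B)$. The term is therefore bounded by a constant times
$$(\log M)^\alpha\,2^i\theta^{-1}4^{-i}B=(\log M)^\alpha\,2^{-(i-i_0)/3}B.$$
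Summing proves the proposition. ∎

## 5. The one-step inequalities

**Lemma 5.1.** The real model satisfies $(O_0)$.

*Proof.* Split $I,J,L$ into thirds $I_s,J_t,L_u$, indexed by $\Omega=\{-1,0,1\}$, and identify their $L_2$ spaces by translation. Apply Lemma 3.1 to the functions $F_{I_sJ_t}$, $G_{J_tL_u}$, $H_{L_uI_s}$, with $\pi$ uniform, the single projection $1$, and $\kappa(s,t,u)=stu$. The associated matrices are $F_{IJ},G_{JL},H_{LI}$, and $\iint T\,dx\,dy=\Lambda_k$.

The three functions have norm at most $3$, so $F',G',H'$ have norm at most $6$. Hölder's inequality gives $|T(F',G',H')|\lesssim\Psi(F')+\Psi(G')+\Psi(H')$. Hence $|\Lambda_k|\lesssim\iint\mathcal D$. It remains to show that
$$\iint\mathcal D\le\mathcal E_{k+1}-\mathcal E_k+\beta(\mathcal P_{k+1}-\mathcal P_k).\tag{5.1}$$

Consider $\mathcal D_2$; the other two terms are symmetric. Put $\ell=\ell_{k+1}$, $J'=y+\Gamma_{k+1}$, and
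$$A(x)=|F_{x+\Gamma_{k+1},J'}|^2,\qquad C(z)=|G_{J',z+\Gamma_{k+1}}^*|^2,$$
$$v(n)=\iint\tau\Phi\big(A(x)+C(n\ell-x-y)\big)\,dx\,dy.$$
Both $A$ and $C$ have norm at most $9$, so $\Phi$ is the $3/2$ power throughout. The positive term of $\iint\mathcal D_2$ is $\mathbb Ev(s+t+u)$, while the corresponding term of $\mathcal E_{k+1}$ is $v(0)$. Since $s+t+u$ is symmetric and bounded, their difference is a fixed nonnegative combination of second differences of $v$.

Let $z=n\ell-x-y$, $A'=A(x+\ell)$ and $C'=C(z+\ell)$. Then $v(n+2)-2v(n+1)+v(n)$ is the integral of
$$\tau\big[\Phi(A+C)+\Phi(A'+C')-\Phi(A+C')-\Phi(A'+C)\big].$$
By convexity, the subtracted terms total at least $2\tau\Phi(\bar X)$, where $\bar X=\frac12(A+C+A'+C')$. The tangent inequalities at $A+C$ and $A'+C'$, followed by Lemma 2.1(c), bound the expression by
$$\tfrac34d(A+C,A'+C')\le\tfrac32d(A,A')+\tfrac32d(C,C').$$

Put $A_s=A(x+s\ell)$ and $D^2=\mathbb E_sA_s=|F_{IJ'}|^2$. Then $\|D\|_\infty\le\sqrt3$ and $A_s^{1/2}\le\sqrt3D$. Lemma 2.1(a) gives
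$$d(A_0,A_1)\lesssim\mathbb E_s\tau\big(D(A_s^{1/2}-D)^2\big)\lesssim\mathbb E_s\Psi(F_{I_sJ'})-\Psi(F_{IJ'}).$$
Also $\Psi(F_{IJ})\le\mathbb E_t\Psi(F_{IJ_t})$, because $|F_{IJ}^*|^2=\mathbb E_t|F_{IJ_t}^*|^2$. Thus $\iint d(A,A')$ is bounded by a constant times the contribution of $F$ to $\mathcal P_{k+1}-\mathcal P_k$. In particular that contribution is nonnegative. The same holds for $G$ and $H$, which proves (5.1). ∎

To recover the Hilbert kernel, note that $\eta$ is odd, bounded and supported in $[-\frac32,\frac32]$. Let $c=\int_0^\infty\eta$. If $w$ is a sum of three independent uniform variables on $[-\frac12,\frac12]$, then $\mathbb P(w<-1)=1/48$, and
$$2c=\mathbb E\big[stu\,\operatorname{sgn}(s+t+u+w)\big]=\tfrac1{27}\big(2-6\cdot\tfrac{23}{24}\big)\ne0.$$
Integrate $\sum_kK_k$ over $3^{N-1}\le\ell_0\le3^N$ against $d\ell_0/\ell_0$. The result is
$$K(t)=\frac1t\int_{3^{-N}|t|}^{|t|}\eta.$$
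This kernel is uniformly bounded, vanishes for $|t|>\frac32\,3^N$, and satisfies
$$K(t)=c/t+O(3^{-N})\qquad(|t|\ge\tfrac32).\tag{5.2}$$
By Proposition 4.1, the triangular form with kernel $K$ is $O(B\log M)$ on step functions of type $M$.

**Lemma 5.2.** Let $\Omega=\mathbb Z_m$, $\zeta=e^{2\pi i/m}$, and $\kappa_j=\sum_{a=1}^j\zeta^{-a(x+y+z)}$ for $0\le j<m$. For any orthogonal projections $P_j$ with sum $1$, and any $F,G,H$ of type $M$ on $\Omega^2$,
$$|T_P(F,G,H)|\lesssim B(F,G,H)\log M.$$

*Proof.* Let $\lambda(t)$ be the average of $\tau(FGH)$ over $x+y+z=t$. Split the two functions other than the one bounded by $1$ into small and large parts. Hölder's inequality, (2.1), and $\|A_l\|_1\le\|A_l\|_2^2$ give $|\lambda(t)|\lesssim B$.

Extend the functions periodically to the integers $0\le x,y<m$, $|z|\le10m$. Then extend them to step functions on the unit squares centered at these points. This multiplies $B$ by $O(m^2)$. Choose $m\le3^N<3m$. The real form with kernel $K$ equals $m^2\sum_{t\in\mathbb Z}K^\sharp(t)\lambda(t)$, where $K^\sharp(t)=\mathbb EK(t+w)$. By (5.2), $K^\sharp$ differs from $c\,t^{-1}1_{0<|t|<m/2}$ by $O(1)$ in $\ell_1$. Hence
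$$\Big|\sum_{0<|t|<m/2}\lambda(t)/t\Big|\lesssim B\log M.$$
For $0<|t|\le m/2$ we have $m^{-1}(\zeta^t-1)^{-1}=(2\pi it)^{-1}+O(1/m)$. So the triangular form on $\mathbb Z_m$ with kernel $k(t)=1_{t\ne0}/(\zeta^t-1)$ is $O(B\log M)$.

Finally, with $U=\sum_j\zeta^{-j}P_j$ and $t=x+y+z$,
$$\sum_j\kappa_jP_j=1_{t=0}\sum_jjP_j+k(t)(1-U^t).$$
The first term is estimated like $\lambda(0)$. The factor $U^t$ is absorbed by replacing $G,H$ with $GU^{y+z}$ and $U^xH$. ∎

**Lemma 5.3.** The Vilenkin model satisfies $(O_1)$.

*Proof.* Split $I$ into $I_s=x+s\mathbf e_k+\Gamma_{k+1}$, $s\in\mathbb Z_{m_k}$, and split $J,L$ likewise. Apply Lemma 3.1 to $F_{I_sJ_t}$, $G_{J_tL_u}$, $H_{L_uI_s}$. Use the kernels of Lemma 5.2, the projections $P_{k,j}$, and the uniform probability $\pi$ on $s+t+u=0$.

The operators (3.1) have kernels
$$\mathbb E_{y'\in J}G(y',z)^*G(y',z')+\mathbb E_{x'\in I}H(z,x')H(z',x')^*.$$
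By (4.1) these commute with $\sigma(\mathbf e_k)$, as required. We have exactly $\iint T_P=\Lambda_k$ and $\iint\mathcal D=E_{k+1}-E_k$. The functions $F'/2,G'/2,H'/2$ have type $M$. Lemmas 3.1 and 5.2 therefore give $|T_P|\lesssim\mathcal D\log M$, and we integrate. ∎

In both models we have now proved
$$|\Lambda(F,G,H)|\lesssim(\log M)^2B(F,G,H)\qquad\text{for triples of type }M.\tag{5.3}$$

## 6. Proofs of Theorems 1 and 4

**Interpolation.** Take a triple of contractions whose supports have traces at most $\nu_1\ge\nu_2\ge\nu_3$, numbered in this order. Multiply the $j$th by $(\nu_1/\nu_j)^{1/2}$. The new triple has $B\le24\nu_1$, so (5.3) gives
$$|\Lambda|\lesssim(\nu_2\nu_3)^{1/2}\log^2(2\nu_1/\nu_2).\tag{6.1}$$
If $\sum1/p_j=1$, then
$$(\nu_2\nu_3)^{1/2}=(\nu_2/\nu_1)^{1/p_1}(\nu_3/\nu_2)^{1/2-1/p_3}\prod_j\nu_j^{1/p_j}.$$

Let $\mu_F$ be the singular value function of $F$. Decompose $F=\sum_{i\in\mathbb Z}F_i$, where $F_i=F1_{(\mu_F(2^{i+1}),\,\mu_F(2^i)]}(|F|)$. Then $\|F_i\|_\infty\le\mu_F(2^i)$, and the support of $F_i$ has trace at most $2^{i+1}$. Do the same for $G,H$. This preserves step functions and covariance.

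If all $p_j\in(2,\infty)$, we obtain, for some $\varepsilon>0$,
$$|\Lambda(F_i,G_j,H_k)|\lesssim2^{-\varepsilon(|i-j|+|j-k|)}\,2^{i/p_1}\mu_F(2^i)\,2^{j/p_2}\mu_G(2^j)\,2^{k/p_3}\mu_H(2^k).$$
Hölder's inequality for sequences gives
$$|\Lambda(F,G,H)|\lesssim\|F\|_{p_1}\|G\|_{p_2}\|H\|_{p_3}.\tag{6.2}$$

In deriving (6.1), only the $L_2$ norm of the third function mattered. We may therefore leave one function undecomposed and normalize it in $L_2$. The same calculation gives
$$|\Lambda(F,G,H)|\lesssim\|F\|_2\|G\|_{p,s}\|H\|_{r,s'}\tag{6.3}$$
for $1/p+1/r=1/2$, $p,r<\infty$ and $1\le s\le\infty$. The roles of the three functions in (6.3) may be permuted.

By (5.2) and dilation, each truncation of $c/t$ differs from a dilate of some $K$ by a kernel of uniformly bounded $L_1$ norm. Thus (6.2), Hölder's inequality and density prove Theorem 4.

**The Carleson form.** Classifying $j<n$ by the highest digit at which it differs from $n$ gives Paley's identity:
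$$\sum_{j<n}\phi_j=\phi_n\sum_kM_k1_{\Gamma_k}\sum_{a=1}^{n_k}r_k^{-a}.\tag{6.4}$$
For $f,a_n,b_n$ on the finite group $\Gamma$, take $\mathcal A=\mathcal M\otimes\mathbb M_{M_N}$, $\sigma(u)=\sum\phi_n(u)e_{nn}$, and
$$F=f(-x-y)\otimes e_{00},\quad G=\sum_n\phi_n(y+z)a_n(z)\otimes e_{0n},\quad H=\sum_n\phi_n(x)b_n(z)\otimes e_{n0}.$$
This triple is covariant. By (6.4), $\Lambda(F,G,H)=\sum_n\tau((S_nf)a_nb_n)$, where the trace now includes integration. From (6.2), (6.3) and density we get, for finite sequences in setting (V),
$$\Big|\sum_n\tau\big((S_nf)a_nb_n\big)\Big|\lesssim\|f\|_X\,\Big\|\Big(\sum a_na_n^*\Big)^{1/2}\Big\|_Y\Big\|\Big(\sum b_n^*b_n\Big)^{1/2}\Big\|_Z.\tag{6.5}$$
Here, with $2<p<\infty$ and $1/p+1/r=1/2$, the triple $(X,Y,Z)$ is any of
$$(L_p,L_{2p'},L_{2p'}),\qquad(L_2,L_{4,2},L_{4,2}),\qquad(L_{p,1},L_r,L_2).$$

Inequality (6.5) transfers to the other two settings. In (R), the Vilenkin group of the doubled sequence acts by trace-preserving automorphisms with $\gamma_x(V_j)=\phi_j(x)V_j$. Apply (V) to $\gamma_x(f)$, $\gamma_x(a_n)$ and $\gamma_x(b_n)$.

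In (T), let $f$ be a polynomial, and let $d$ exceed its degree and all the indices $n$. Put $m=2d+2$ and $\tilde f(x)=\zeta^{dx}f(\cdot+x/m)$ for $x\in\mathbb Z_m$. Then
$$\zeta^{dx}(S_nf)(\cdot+x/m)=(S_{d+n+1}-S_{d-n})\tilde f(x).$$
Apply the inequality on $\mathbb Z_m$ twice, with coefficient algebra $\mathcal N$ and test functions $\zeta^{-dx}a_n(\cdot+x/m)$ and $b_n(\cdot+x/m)$.

**Majorants.** For $g_n\ge0$ and $g=\sum g_n$, take $a_n=b_n=g_n^{1/2}$ in (6.5). This gives
$$\Big|\sum\tau((S_nf)g_n)\Big|\lesssim\|f\|_p\|g\|_{p'},\qquad\Big|\sum\tau((S_nf)g_n)\Big|\lesssim\|f\|_2\|g\|_{2,1}.$$
Taking instead $b_n=((S_nf)a_n)^*$ gives
$$\sum\tau(|S_nf|^2g_n)\lesssim\|f\|_{p,1}^2\|g\|_{(p/2)'}.$$

Suppose that self-adjoint $x_n$ satisfy $\sum\tau(x_ng_n)\le A\|\sum g_n\|$ in one of these norms. We may include $0$ among the $x_n$. On self-adjoint $v$ define
$$\rho(v)=\inf\Big\{A\Big\|v+\sum g_n\Big\|-\sum\tau(x_ng_n):g_n\ge0\Big\}.$$
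This functional is sublinear, $|\rho(v)|\le A\|v\|$, and $\rho(-g)\le-\tau(x_ng)$ for $g\ge0$. Hahn–Banach gives an element $h$ of the dual space with norm at most $A$ and $h\ge x_n$ for all $n$.

Apply this to $\pm\operatorname{Re}S_nf$ and $\pm\operatorname{Im}S_nf$ and add the four majorants. Since $L_{2,1}^*=L_{2,\infty}$, this proves (a) and (b). Applying it to $|S_nf|^2$ proves (c).

**Convergence.** Let $f\in L_p$ with $2\le p<\infty$. Choose polynomials $f_j$ with $\|f-f_j\|_p\le4^{-j}$. Let $h_j$ be the majorant for $f-f_j$, plus $|\operatorname{Re}(f-f_j)|+|\operatorname{Im}(f-f_j)|$. The projections $e_j=1_{[0,2^{-j}]}(h_j)$ satisfy $\tau(1-e_j)\lesssim2^{-jp}$.

For large $n$ we have $S_nf_j=f_j$, and hence $\|e_j(S_nf-f)e_j\|_\infty\le4\cdot2^{-j}$. The projections $\bigwedge_{j\ge j_0}e_j$ give b.a.u. convergence.

The same argument with (c) gives almost uniform convergence on $L_{p,1}$ for $p>2$. Finally, $L_p\subset L_{p_0,1}+L_{p_1,1}$ when $2<p_0<p<p_1$. This completes the proof of Theorem 1. ∎

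## 7. Proof of Theorem 2

In setting (R), let $r_k$ denote the clock matrix $A_k$. The following construction then applies in both settings.

Fix $d$, and let $N$ be a power of two with $M_d/2<N\le M_d$. Choose matrix units $e_{ij}$, $0\le i,j<N$, in the first $d$ tensor factors of $\mathcal R$, with $\tau(e_{jj})=1/M_d$. Let $(h_{ij})$ be a Hadamard matrix of order $N$. Define
$$\chi_j=r_{d+N+j}\prod_{i:\,h_{ij}=1}r_{d+i}^{\,m_{d+i}-1},\qquad f_d=N^{-1/2}\sum_{i,j}r_{d+i}\,\chi_j\,e_{ij}.$$
The operator $f_d$ is a column times a row. It has norm $N^{1/2}$ and support of trace $1/M_d$. Thus
$$\|f_d\|_p\le N^{1/2-1/p}.$$

The frequencies in column $j$ have their leading digit at $r_{d+N+j}$. So different columns occupy disjoint frequency intervals $[n_j^-,n_j^+)$. Let $n_j$ be the index of $\chi_j$. Multiplication by $r_{d+i}$ changes one digit of $n_j$. It changes it from $m_{d+i}-1$ to $0$ if $h_{ij}=1$, and from $0$ to $1$ otherwise. In (R), the matrix units involve only lower digits and do not affect this comparison. Consequently
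$$(2S_{n_j}-S_{n_j^-}-S_{n_j^+})f_d=v_j:=N^{-1/2}\chi_j\sum_ih_{ij}r_{d+i}e_{ij}.$$

Orthogonality of the Hadamard columns gives $v_j^*v_{j'}=\delta_{jj'}e_{jj}$. So the $v_j$ are partial isometries with orthogonal supports and orthogonal ranges. If $\tau(1-e)\le1/16$, then
$$\sum_j\|v_j-ev_je\|_2^2\le2\tau(1-e)\le\tfrac14\sum_j\|v_j\|_2^2.$$
Hence $\|ev_je\|_2\ge\frac12\|v_j\|_2$ for some $j$. The support of $ev_je$ has trace at most $\|v_j\|_2^2$, so $\|ev_je\|_\infty\ge\frac12$.

Choose $d_{s+1}\ge d_s+2N_s$, where $N_s$ corresponds to $d_s$, and put $f=\sum_ssf_{d_s}$. This series converges in $L_p$ for every $p<2$. Its summands have different leading digits. The calculation above therefore gives $\sup_n\|e(S_nf)e\|_\infty\ge s/8$ for every $s$. ∎

## 8. Proof of Theorem 3

By Theorem 1 and Marcinkiewicz interpolation, it suffices to prove weak type $(p,p)$ for $1<p<2$, uniformly on the finite groups $\Gamma=\prod_{k<N}\mathbb Z_{m_k}$. Fix such a $p$, and put $q=p'+1$ and $r=q'$. Constants may now depend on $p$.

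We use the vector-valued Carleson–Hunt theorem [17]: the maximal partial sum operator on $\mathbb T$, applied coordinatewise, is bounded on $L_a(\ell_b)$ for $1<a,b<\infty$. The same holds uniformly for $\mathcal Ch=\max_j|S_jh|$ on $\mathbb Z_m$.

To see this, take a de la Vallée Poussin kernel $W$ with $\hat W=1$ on $[-m,m]$ and $|W(\theta)|\lesssim m(1+m|\theta|)^{-2}$. Put $\tilde h(\theta)=\mathbb E_xh(x)W(\theta-x/m)$. Then $S_jh(x)$ is the value at $x/m$ of $W$ convolved with the Fourier projection of $\tilde h$ onto $[0,j)$. Schur's test gives the claim.

For $|v|\le G$ define
$$X=|f|^{q-1}+G,\qquad\beta(f,v,X)=|f|^2X^{2-r}+|v|^2X^{r-2},\qquad b(f,v,G)=C_0X^r+\beta,$$
where $C_0$ is large and $b=0$ when $X=0$. Since $|f|\le X^{r-1}$, we have $\beta\le2X^r$ and $|\nabla_fb|\lesssim X$.

**Lemma 8.1.** Let $f,g_j,G_j$ be functions on $\mathbb Z_m$ with $|g_j|\le G_j$, for $0\le j<m$. Put $\chi_j(x)=\zeta^{jx}$, $v=\sum g_j$, $G=\sum G_j$, and $X_j=|\hat f(j)|^{q-1}+\mathbb EG_j$. Define
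$$T(h)=\sum_j\mathbb E(g_jS_jh),\qquad\Delta=\mathbb Eb(f,v,G)-\sum_jb\big(\hat f(j),\mathbb E\chi_jg_j,\mathbb EG_j\big).$$
There is a function $w$ with $0\le w\le G+\mathbb EG$ such that $|T(h)|\le\mathbb E(w\,\mathcal Ch)$ for all $h$, and
$$|T(f)|+\mathbb E\,w^2\big(w+\max_jX_j\big)^{r-2}\lesssim\Delta.$$

*Proof.* Let $X_i=\max X_j$. The case $X_i=0$ is trivial. Scaling $f$ by $\lambda$ and $g_j,G_j$ by $\lambda^{q-1}$, we may assume $X_i=1$. Put
$$G'=G-G_i,\qquad v_0=\mathbb E\chi_ig_i,\qquad w=|\chi_ig_i-v_0|+G'.$$
Then $w\le G+\mathbb EG$. The bound on $T(h)$ holds because $S_ih$ is orthogonal to $\chi_i$.

Let $D=\mathbb EX^r-\sum X_j^r$ and $\rho(X)=X^r-1-r(X-1)\ge0$. Since $q-1\ge2$, Parseval's identity gives $\sum X_j^r\le\sum X_j\le\mathbb EX$. Hence
$$D\ge\mathbb E\rho(X)+(r-1)(\mathbb EX-1),\qquad\mathbb EG'\le\sum_{j\ne i}X_j\le\mathbb EX-1\lesssim D.\tag{8.1}$$

Write $\bar\chi_if=\hat f(i)+f'$ and $\chi_iv=v_0+v'$. Let $L$ be the affine Taylor polynomial of $\beta$ at $(\hat f(i),v_0,1)$, evaluated at $(\bar\chi_if,\chi_iv,X)$. Then, pointwise,
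$$Q:=|f'|^2+|f'|^q+\min(|v'|^2,|v'|^r)\le C(\beta-L)+C'\rho(X).$$
Indeed, if $|X-1|\le\frac12$, then $f',v'$ are bounded and
$$\beta-L=|f'|^2X^{2-r}+|v'|^2X^{r-2}+O\big((|f'|+|v'|)|X-1|+|X-1|^2\big).$$
If $|X-1|>\frac12$, then $Q+|L|\lesssim1+X^r\lesssim\rho(X)$.

We have $\mathbb Ef'=0$ and $|\mathbb Ev'|\le\mathbb EG'$. By (8.1), $\mathbb EL=\beta(\hat f(i),v_0,1)+O(D)$. The $\beta$ terms of $\Delta$ with $j\ne i$ also total $O(D)$. For large $C_0$ we conclude that $D+\mathbb EQ\lesssim\Delta$.

Now $w\le|v'|+2G'$ and $\min(G'^2,G'^r)\lesssim G'+\rho(X)$. Thus $\mathbb E\min(w^2,w^r)\lesssim\Delta$, which gives the required bound on $w$. Finally, Young's inequality and the bounds for $\mathcal C$ on $L_2$ and $L_q$ give
$$|T(f)|\le\mathbb EG'+\mathbb E\big(w\,\mathcal C(\chi_if')\big)\lesssim\mathbb E\big[G'+\min(w^2,w^r)+|f'|^2+|f'|^q\big]\lesssim\Delta.\qquad∎$$

Return to $\Gamma$. Let $\mathbb E_k$ denote averaging over cosets of $\Gamma_k$, and put
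$$A_k=\{\mathbb E_i|f|^p\le1\text{ for all }i\le k\}.$$
Doob's inequality gives $|A_N^c|\le\|f\|_p^p$. Let $g_n$ be functions supported in $A_N$ with $G=\sum|g_n|\le1$.

For a string of digits $\omega=(\omega_k,\dots,\omega_{N-1})$, called a string of level $k$, put $\phi_\omega=\prod_{i\ge k}r_i^{\omega_i}$. Write $n\in\omega$ if $n$ has these digits. Define
$$f_\omega=\mathbb E_k(\bar\phi_\omega f),\qquad v_\omega=\mathbb E_k\sum_{n\in\omega}\phi_\omega g_n,\qquad G_\omega=\mathbb E_k\sum_{n\in\omega}|g_n|,$$
and $\mathcal B_k=\int_{A_k}\sum_\omega b(f_\omega,v_\omega,G_\omega)$. Hausdorff–Young gives
$$\Big(\sum_\omega|f_\omega|^{q-1}\Big)^{1/(q-1)}\le(\mathbb E_k|f|^p)^{1/p}.\tag{8.2}$$

Fix a coset of $\Gamma_k$ in $A_k$ and a string $\omega$ of level $k+1$. Apply Lemma 8.1 in the variable $x_k$ to
$$f_\omega1_{A_{k+1}},\qquad\mathbb E_{k+1}\sum_{n\in(j,\omega)}\phi_\omega g_n,\qquad\mathbb E_{k+1}\sum_{n\in(j,\omega)}|g_n|.$$
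Denote the resulting objects by $T_\omega,\Delta_\omega,w_\omega,X_{j,\omega}$. By (6.4),
$$\sum_n\int g_nS_nf=\sum_k\int_{A_k}\sum_\omega T_\omega(f_\omega).$$

Put $\epsilon_k=\mathbb E_k(|f|^p1_{A_k\setminus A_{k+1}})$, so that $\sum_k\int\epsilon_k\le\|f\|_p^p$. On $A_k\setminus A_{k+1}$ we have $\mathbb E_{k+1}|f|\le\mathbb E_{k+1}|f|^p$. So on our coset the $j$th Fourier coefficient of $f_\omega1_{A_{k+1}}$ differs from $f_{(j,\omega)}$ by at most $\epsilon_k$. By (8.2), $\sum_{j,\omega}X_{j,\omega}\le2$, and the same holds without the cutoff $1_{A_{k+1}}$. Using $|\nabla_fb|\lesssim X$, we obtain
$$\int_{A_k}\sum_\omega\Delta_\omega\le\mathcal B_{k+1}-\mathcal B_k+C\int\epsilon_k.\tag{8.3}$$

It remains to estimate the discarded parts $h_\omega=f_\omega1_{A_k\setminus A_{k+1}}$. Put $Y_\omega=w_\omega+\max_jX_{j,\omega}$, so that $\sum Y_\omega\le4$. Since $p'>2$, Hölder's inequality gives
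$$\|(w_\omega)\|_{\ell_r}^{p'}\lesssim\|(w_\omega)\|_{\ell_r}^2\lesssim\sum_\omega w_\omega^2Y_\omega^{r-2}.$$
Young's inequality, the bound for $\mathcal C$ on $L_p(\ell_q)$, (8.2) and Lemma 8.1 now give
$$\sum_\omega|T_\omega(h_\omega)|\le\mathbb E_k\|(\mathcal Ch_\omega)\|_{\ell_q}^p+\mathbb E_k\|(w_\omega)\|_{\ell_r}^{p'}\lesssim\epsilon_k+\sum_\omega\Delta_\omega.$$

Sum over $k$ and use (8.3). Since $|f|\le1$ on $A_N$,
$$\Big|\sum_n\int g_nS_nf\Big|\lesssim\|f\|_p^p+\mathcal B_N\lesssim\|f\|_p^p+\|G\|_1.$$
Let $C$ be the resulting constant and put $E=A_N\cap\{\max_n|S_nf|>2C\}$. Choose the $g_n$ to linearize the maximum on $E$, with $G=1_E$. Then $2C|E|\le C(\|f\|_p^p+|E|)$, so $|E|\le\|f\|_p^p$. Together with the bound on $|A_N^c|$ and homogeneity, this is weak type $(p,p)$. ∎

## References

1. P. Billard, *Sur la convergence presque partout des séries de Fourier–Walsh des fonctions de l'espace $L^2(0,1)$*, Studia Math. 28 (1967).
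2. L. Carleson, *On convergence and growth of partial sums of Fourier series*, Acta Math. 116 (1966).
3. D. Chen and G. Hong, *Vector-valued partial sums on unbounded Vilenkin systems*, arXiv:2609.22714.
4. Z. Chen, Q. Xu and Z. Yin, *Harmonic analysis on quantum tori*, Comm. Math. Phys. 322 (2013).
5. I. Cuculescu, *Martingales on von Neumann algebras*, J. Multivariate Anal. 1 (1971).
6. P. Dodds, S. Ferleger, B. de Pagter and F. Sukochev, *Vilenkin systems and generalized triangular truncation operator*, Integral Equations Operator Theory 40 (2001).
7. P. Dodds, B. de Pagter and F. Sukochev, *Noncommutative Integration and Operator Theory*, Birkhäuser, 2023.
8. J. Gosselin, *Almost everywhere convergence of Vilenkin–Fourier series*, Trans. Amer. Math. Soc. 185 (1973).
9. G. Hong, S. Wang and X. Wang, *Pointwise convergence of noncommutative Fourier series*, Mem. Amer. Math. Soc. (2024).
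10. G. Hong and T. Zhao, *The weak type (1,1) estimate of Dirichlet means for unbounded noncommutative Vilenkin systems*, arXiv:2609.30779.
11. R. Hunt, *On the convergence of Fourier series*, in Orthogonal Expansions and their Continuous Analogues, 1968.
12. T. Hytönen and M. Lacey, *Pointwise convergence of vector-valued Fourier series*, Math. Ann. 357 (2013).
13. Y. Jiao, S. Luo, T. Zhao and D. Zhou, *Almost uniform convergence for noncommutative Vilenkin–Fourier series*, arXiv:2506.14431.
14. V. Kovač, C. Thiele and P. Zorin-Kranich, *Dyadic triangular Hilbert transform of two general functions and one not too general function*, Forum Math. Sigma 3 (2015).
15. OpenAI, *The maximal triangular Hilbert transform at the symmetric point*, preprint, github.com/openai/math, September 2026.
16. OpenAI, *Annular variation of the triangular Hilbert transform at the symmetric point*, preprint, github.com/openai/math, October 2026.
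17. J. L. Rubio de Francia, F. Ruiz and J. L. Torrea, *Calderón–Zygmund theory for operator-valued kernels*, Adv. Math. 62 (1986).
18. P. Sjölin, *An inequality of Paley and convergence a.e. of Walsh–Fourier series*, Ark. Mat. 7 (1969).
19. W.-S. Young, *Mean convergence of generalized Walsh–Fourier series*, Trans. Amer. Math. Soc. 218 (1976).
20. W.-S. Young, *Almost everywhere convergence of lacunary partial sums of Vilenkin–Fourier series*, Proc. Amer. Math. Soc. 124 (1996).
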